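# Hadamard matrices of order 2ᵗn exist for an absolute constant t

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $t$ such that a Hadamard matrix of order $2^tn$ exists for every positive integer $n$. Consequently the orders of Hadamard matrices have positive density and bounded gaps, and Hadamard's determinant bound is sharp up to an absolute constant factor in every order.

## 1. Introduction

A *Hadamard matrix* of order $n$ is a $\{\pm1\}$-matrix $H$ with $HH^{\mathsf T}=nI$. A *complex Hadamard matrix* has entries in $\mathbb U=\{\pm1,\pm i\}$ and satisfies $HH^*=nI$. The Hadamard conjecture asserts that a Hadamard matrix of order $4n$ exists for every $n$. Egan, Ó Catháin and Swartz [7] studied maps from Butson matrices to real ones in the hope of reaching new orders. We reach new orders by constructing complex Hadamard matrices and applying the simplest such map.

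### Previous results

For odd $n$, let $t(n)$ be the least $t$ for which a Hadamard matrix of order $2^tn$ exists. The conjecture says that $t(n)\le 2$.

- Seberry [14] proved in 1976 that $t(n)\le 2\log_2 n+O(1)$. The coefficient was lowered by Craigen [3], Livinskyi [10] and others. Du and Jiang [5] obtained $t(n)\le 6\lfloor\frac1{40}\log_2n\rfloor+10$.
- The paper [17] reports, in its discussion of symmetric Hadamard matrices, a claim of Kolpakov that the exponent can be taken to be $2^{O(3^{\log^*n})}$. I know this claim only through [17] and do not use it. This bound also tends to infinity.
- De Launey and Gordon [4] showed that at least $\frac{x}{\log x}\exp\big((0.8178\ldots+o(1))(\log\log\log x)^2\big)$ integers up to $x$ are Hadamard orders.
- For $4\mid n$, partial Hadamard matrices with $n$ columns and $n-O(n^{3/4})$ rows are constructed in [16].

The October 2026 survey of Egan, Kotsireas, London and Ó Catháin [6] asks whether $t(n)$ is bounded. It also asks the weaker question of whether the Hadamard orders contain any infinite arithmetic progression. We answer both questions.

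### New results

**Theorem 1.** *There is an absolute constant $t$ such that a Hadamard matrix of order $2^tn$ exists for every positive integer $n$.*

**Corollary 2.** *The Hadamard orders have bounded gaps and positive lower density. Moreover, there is an absolute constant $\gamma>0$ such that, for every $n$, some $n\times n$ matrix with entries $\pm1$ has determinant at least $\gamma n^{n/2}$.*

*Proof.* The first assertion is immediate. Let $h\le n$ be the largest Hadamard order, and put $d=n-h$. Brent, Osborn and Smith [1] proved that the maximal determinant is at least
$$n^{n/2}\,(2/\pi e)^{d/2}\big(1-d^2\sqrt{\pi/2h}\big).$$
By Theorem 1, $d<2^t$. This settles all large $n$, and the maximal determinant is positive for every $n$. ∎

The constant $t$ produced by the proof is enormous, and I have not tried to optimise it. The Hadamard conjecture itself is not proved here.

### Method

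The construction is additive. We form direct sums of weighing matrices that have the same weight but different orders. We then fill in their zeros by a bounded number of Sylvester-type operations, which depend only on where the zeros are.

Section 2 constructs polynomial matrices of arbitrary length whose size contains only a bounded power of two, apart from a factor that we may prescribe. Section 3 develops the operations on supports and proves an addition lemma. Sections 4 and 5 construct the input for that lemma. Section 6 chooses the parameters.

### Results used

1. **Skew matrices.** A Hadamard matrix $H$ is *skew* if $H+H^{\mathsf T}=2I$. One exists in order $p+1$ for each prime $p\equiv3\pmod4$ (Paley [13]). One also exists in each order $2^j$, by the doubling $H\mapsto\left(\begin{smallmatrix}H&H\\-H^{\mathsf T}&H^{\mathsf T}\end{smallmatrix}\right)$.
2. **Fourth powers.** A Hadamard matrix of order $4x^4$ exists for every odd $x$ (Muzychuk and Xiang [12]), and hence for every $x\ge1$.
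3. **Finiteness.** $t(n)$ is finite for every odd $n$ [14].
4. **Complex to real.** A complex Hadamard matrix of order $n$ gives a Hadamard matrix of order $2n$ (Cohn [2], Turyn [15]; see [7]).
5. **Liouville's theorem.** Every nonnegative integer is a sum of 53 fourth powers of nonnegative integers.
6. **Linnik's theorem.** Every reduced residue class modulo $Q$ contains a prime of size $O(Q^{5.5})$ (Heath-Brown [9]).

We write $J_n$ for the all-ones matrix, $E=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and $[n]=\{1,\dots,n\}$. A *weighing matrix* is a square matrix $W$ with entries in $\mathbb U\cup\{0\}$ such that $WW^*$ is scalar. Its support is the $0/1$ matrix $|W|$.

## 2. Polynomial arrays

We begin with a variant of the usual two-block construction.

**Lemma 3.** *Let $U,V$ be $q\times q$ matrices over a complex $*$-algebra, with $UU^*=U^*U=uI$ and $VV^*=V^*V=vI$ for real numbers $u,v$. Suppose that every entry of $U$ commutes with every entry of $V$, and that $q$ is a Hadamard order. Then there is a matrix $W$ of order $2q^2$ with $WW^*=2q(u+v)I$ such that:*

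- *each entry in the first $q^2$ rows has the form $\pm x\pm y$;*
- *each entry in the other rows has the form $\pm x^*\pm y^*$.*

*Here $x$ denotes some entry of $U$, and $y$ some entry of $V$.*

*Proof.* The matrix
$$G=\begin{pmatrix}U\otimes I_q&I_q\otimes V\\-I_q\otimes V^*&U^*\otimes I_q\end{pmatrix}$$
satisfies $GG^*=(u+v)I$. Index its columns by $(e,j,j')\in\{0,1\}\times\mathbb Z_q^2$, and divide them into $q$ classes according to $j+j'$. Within each class, every row has exactly one position occupied by an entry of $U$ or $U^*$, and exactly one occupied by an entry of $V$ or $-V^*$. Multiply each class on the right by a Hadamard matrix of order $2q$. ∎

Our entries will be Laurent polynomials or complex matrices. In both cases $W^*W=WW^*$ follows, so the lemma can be iterated.

For Laurent polynomials we put $z^*=z^{-1}$. A *$(q,\ell)$-array* is a $q\times q$ matrix $U(z)$ with $UU^*=q\ell I$, each of whose entries has the form $\sum_{j=0}^{\ell-1}u_jz^j$ with all $u_j\in\mathbb U$. These objects are also called complete complementary codes. For $\ell=0$ we take the zero matrix.

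If $q$ is an even Hadamard order, we have three operations.

- **Doubling.** A $(q,\ell)$-array gives a $(q,2\ell)$-array. Multiply on the left by a direct sum of copies of $\left(\begin{smallmatrix}1&z^\ell\\1&-z^\ell\end{smallmatrix}\right)$.
- **Product.** A $(q,\ell)$-array $U$ and a $(q,\ell')$-array $V$ give the $(q,q\ell\ell')$-array $U(z^q)\operatorname{diag}(1,z,\dots,z^{q-1})V(z^{q\ell})$. This is the standard paraunitary product.
- **Sum.** If $\sigma$ is a power of two, arrays with parameters $(q,\ell_1),\dots,(q,\ell_\sigma)$ give a $(2^{\sigma-1}q^\sigma,\sum\ell_j)$-array. For $\sigma=2$, apply Lemma 3 to $U$ and $z^{\ell_1}V$, and multiply the lower half of the rows by $z^{\ell_1+\ell_2-1}$. Then iterate.

**Proposition 4.** *For every $\theta>0$ there are a positive multiple $a$ of $4$ and a power of two $c\ge4$ with the following property. A $(c\nu,\ell)$-array exists whenever $\nu>1$ is an $a$-th power and $0\le\ell\le\nu^\theta$.*

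*Proof.* **Step 1: the case $\theta=1/192$.** Call a square matrix $A(z)=\sum_{j=0}^{\ell-1}A_jz^j$ *sparse of length $\ell$* if $AA^*=\ell I$ and each row of each $A_j$ has exactly one nonzero entry, which lies in $\mathbb U$. Direct sums of sparse matrices of the same length are sparse. Multiplying a sparse matrix on the right by a Hadamard matrix gives an array.

Let $d$ be an odd fourth power. We construct two sparse matrices of length $8d$. The first is $H\operatorname{diag}(1,z,\dots,z^{8d-1})$, where $H$ is a Hadamard matrix of order $8d$.

The second plugs Golay pairs into anticommuting matrices, in the spirit of [3]. Write $d=d_1+\dots+d_s$ as a sum of distinct powers of two. There are polynomials $P_j,Q_j$, each with $d_j$ consecutive coefficients $\pm1$, such that $P_jP_j^*+Q_jQ_j^*=2d_j$. They arise from the pair $(1,1)$ by the rule $(P,Q)\mapsto(P+z^gQ,P-z^gQ)$, where $g$ is the current length. Multiply $P_j$ and $Q_j$ by $z^{1/2+d_1+\dots+d_{j-1}}$, and let $R_{j1},\dots,R_{j4}$ be
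$$P_j+P_j^*,\qquad i(P_j-P_j^*),\qquad Q_j+Q_j^*,\qquad i(Q_j-Q_j^*).$$
These are self-adjoint, and their squares sum to $8d_j$.

Tensor products of Pauli matrices give $4s$ pairwise anticommuting Hermitian monomial matrices $\Gamma_{jl}$ of order $4^s$, with nonzero entries in $\mathbb U$. Let $E_1,\dots,E_4$ be the translation matrices of $\mathbb F_2^2$, and put
$$G(z)=\sum_{j,l}R_{jl}(z)\,\Gamma_{jl}\otimes E_l .$$
Then $G^*=G$ and $G^2=8dI$. The exponents occurring in $G$ are $\pm\frac12,\dots,\pm(d-\frac12)$. In each coefficient of $G$, each row has exactly one nonzero entry in each of the four column classes given by the second tensor factor. Therefore
$$z^{4d-2}\,G(z^4)\,\big(I\otimes\operatorname{diag}(1,z,z^2,z^3)\big)$$
is sparse of length $8d$. Its order is $4^{s+1}\le16d^2$.

The integers $d$ and $4^{s+1}/8$ are coprime. So direct sums of our two matrices give a sparse matrix of length $8d$ and order $8\nu$ for every $\nu\ge2d^3$. This use of coprime orders is familiar for weighing matrices [8].

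Now let $\nu$ be a fourth power. Multiplication by a Hadamard matrix of order $8\nu$, followed by doubling, gives an $(8\nu,8x^4)$-array whenever $8x^4\le\nu^{1/3}$. There is also an $(8\nu,1)$-array. By Liouville's theorem, every $\ell\le\nu^{1/3}$ is a sum of at most $53+7\le 64$ of these lengths. The sum operation gives a $(2^{255}\nu^{64},\ell)$-array. This proves the case $\theta=1/192$, with $a=256$.

**Step 2: from $\theta$ to $5\theta/4$.** Suppose that $a,c$ work for $\theta$. Replacing $a$ by a multiple, we may assume that $\nu$ is large. Put $q=c\nu$ and $X=\nu^\theta$. Arrays of size $q$ exist for all lengths
$$2^jx\quad\text{and}\quad 2^jqxy\qquad(j\ge0,\ \ 0\le x,y\le X).$$
Call these lengths *available*.

Any $\ell\le X$ is available. From any $\ell>X$ we can subtract a length $2^jx$ and leave a nonnegative remainder below $2\ell/X$. Hence every $\ell<qX^2$ is a sum of at most $\sigma_0$ available lengths, where $\sigma_0$ does not depend on $\nu$.

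If $\ell\ge qX^2$, choose $j\ge 0$ such that $w=\ell/(2^jq)$ lies in $(X^2/8,X^2/4]$. Put $u=\lceil\sqrt w\rceil$ and $v=\lceil\sqrt{u^2-w}\rceil=O(X^{1/2})$. Then $0\le u-v\le u+v\le X$ and
$$0\le w-(u-v)(u+v)\le2v .$$
Subtracting the available length $2^jq(u-v)(u+v)$ leaves a nonnegative remainder $O(\ell X^{-3/2})$, which is at most $\ell X^{-4/3}$.

Take a power of two $\sigma\ge16\sigma_0$. Then $\frac43(\sigma-\sigma_0)\ge\frac54\sigma$, so every $\ell\le X^{5\sigma/4}=(\nu^\sigma)^{5\theta/4}$ is a sum of $\sigma$ available lengths. The sum operation gives a $(2^{\sigma-1}c^\sigma\nu^\sigma,\ell)$-array. This is the assertion for $5\theta/4$, with $a\sigma$ in place of $a$. Finitely many repetitions reach any given $\theta$. ∎

Substituting the cyclic shift of order $\ell$ for $z$ gives the following consequence, for $\nu$ as in the proposition:
$$\text{a complex Hadamard matrix of order }c\nu\ell\text{ exists for }1\le\ell\le\nu^\theta.\tag{1}$$

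**From now on we fix $\theta=2000$ and corresponding constants $a$ and $c$.** The word *bounded* means bounded by an absolute constant.

## 3. Operations on supports

A *system* on a finite set $\Omega$ is a nonempty list $\mathcal S$ of subsets of $\Omega$, all of the same size. Repetitions are allowed.

Let $k$ be a power of two. The system has *cost $k$* if there is a weighing matrix with the following two properties:

- its rows are indexed by $\Omega\times[k]$;
- its columns are divided into groups of equal size, one for each member $S$ of $\mathcal S$, and each column in the group of $S$ has support exactly $S\times[k]$.

A system is *cheap* if it has bounded cost. A cost can always be doubled, by tensoring with a Hadamard matrix of order 2. So we may assume that several given systems have the same cost.

**Lemma 5.** *Each of the following operations produces a cheap system from a bounded number of cheap systems.*

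1. ***Juxtaposition.*** *Take systems on disjoint sets, with the same member size and the same ratio $|\mathcal S|/|\Omega|$. Combine their lists on the union of the sets.*
2. ***Concatenation.*** *Take $2^j$ systems on the same set, with the same member size and the same number of members. Combine their lists.*
3. ***Merging.*** *Divide the members of a system into pairs of disjoint sets, and replace each pair by its union.*
4. ***Folding.*** *Take images under a two-to-one surjection $\Omega\to\Omega'$ that is injective on each member.*
5. ***Removing duplication.*** *Pass to $\mathcal S$ from the system $(S\times\mathbb F_2)_{S\in\mathcal S}$, or from the list in which each member of $\mathcal S$ is repeated twice.*

*Proof.* For (1), take the direct sum of the matrices. For (2), take the block matrix $(h_{uv}W_v)_{u,v}$, where $(h_{uv})$ is a Hadamard matrix of order $2^j$ and the $W_v$ are the given matrices. For (3), match the columns of paired groups and replace matched columns $x,y$ by $x+y,x-y$. For (4), do the same with the rows over each fibre; this doubles the cost. For (5), use the same matrix. ∎

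A *marked system* on $\Omega$ is a list of pairs $(S,D)$ with $D\subseteq S\subseteq\Omega$, in which $|S|$ and $|D|$ are constant. We call $D$ the *mark*. A marked system determines two ordinary systems.

- Its *minus system* has the members $S\setminus D$, on $\Omega$.
- Its *plus system* has the members $(S\times\{e\})\cup(D\times\{e+1\})$ for $e\in\mathbb F_2$, on $\Omega\times\mathbb F_2$.

We call the marked system *minus-cheap* or *plus-cheap* when the corresponding system is cheap.

All five operations apply to marked systems. We impose disjointness or injectivity on the sets $S$, require marks of equal size, and carry the marks along. Each operation induces the same operation on the minus system and on the plus system; in the latter, we merge members with the same $e$. Hence the operations preserve both kinds of cheapness.

The next lemma adds two orders when the marks on one side match those on the other.

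**Lemma 6 (addition).** *Let $B=A\sqcup K$ with $|K|=2s$. Let $\mathcal A,\mathcal K,\mathcal B$ be lists of $s$-subsets of $A,K,B$, with $|A|,|K|,|B|$ members respectively. Assume the following.*

1. *The list $\mathcal K$ splits into pairs of sets that are complementary in $K$.*
2. *There is a partition $B=B^1\sqcup B^2$. For $j=1,2$ there is an involution $\pi^j$ of $B$, supported on $B^j$, that fixes at least $|K\cap B^j|$ points of $A\cap B^j$.*
3. *There is a bijection from the combined list $\mathcal A,\mathcal K$ to $\mathcal B$ of the form $D\mapsto\gamma_DD$, with $\gamma_D\in\langle\pi^1,\pi^2\rangle$.*
4. *The marked system $(A,D)_{D\in\mathcal A}$ on $A$ is plus-cheap, and the marked system $(B,D)_{D\in\mathcal B}$ on $B$ is minus-cheap.*

*Then there is a complex Hadamard matrix of order $k(|A|+|B|)$, where $k$ is a bounded power of two.*

*Proof.* Put $Z=A_0\sqcup A_1\sqcup K$, where $A_0,A_1$ are copies of $A$. For $e\in\mathbb F_2$, let $\iota_e:B\to Z$ send $A$ to $A_e$ and fix $K$.

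*A 2-group on $Z$.* We construct a permutation group $G$ on $Z$, of order dividing 64, with this property:
$$\text{for every }e\text{ and every }\gamma\in\langle\pi^1,\pi^2\rangle\text{, some }g\in G\text{ satisfies }g\iota_e=\iota_e\gamma.\tag{2}$$
Fix $j$, write $\pi=\pi^j$, and put $A'=\{x\in A:\pi x\in K\}$. By assumption 2, there is an involution $\delta$ of $A$ that exchanges $A'$ with a set of $\pi$-fixed points of $A\cap B^j$ and fixes everything else.

Let $g_0$ act as $\pi$ on $\iota_0B$ and as $\delta$ on $A_1$. Let $g_1$ act as $\pi$ on $\iota_1B$ and trivially on $A_0$. Both have square 1. For $x\in A'$, the four points
$$\iota_0x,\quad\pi x,\quad\iota_1x,\quad\iota_1\delta x$$
form an orbit of $\langle g_0,g_1\rangle$, with consecutive points exchanged by $g_0,g_1,g_0$. All other orbits have at most two points. Hence $(g_0g_1)^4=1$, and $\langle g_0,g_1\rangle$ has order dividing 8. The groups obtained for $j=1,2$ have disjoint supports. Their product $G$ satisfies (2).

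*A cheap system on $Z\times\mathbb F_2$.* Juxtapose the plus system on $A\times\mathbb F_2$ with two copies of the minus system on $B$. This is allowed, because all members have size $|A|+s=|B|-s$ and each system has as many members as points. Place $A\times\{e\}$ on $A_e\times\{e\}$, and place copy $e$ of $B$ on $\iota_{e+1}B\times\{e\}$. These sets partition $Z\times\mathbb F_2$.

For $D\in\mathcal A$ and $e\in\mathbb F_2$, merge the plus member indexed by $(D,e)$ with the member $B\setminus\gamma_DD$ of copy $e$. They are disjoint, and their union is
$$\big((Z\setminus\iota_{e+1}\gamma_DD)\times\{e\}\big)\ \cup\ \big(\iota_{e+1}D\times\{e+1\}\big).$$
For each complementary pair $D,D'$ in $\mathcal K$ and each $e$, merge the corresponding members of copies $e$ and $e+1$. Their union is
$$\big(\iota_{e+1}\gamma_D(B\setminus D)\times\{e\}\big)\ \cup\ \big(\iota_e\gamma_{D'}(B\setminus D')\times\{e+1\}\big).$$
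Every member has now been used exactly once.

The sets $\iota_{e+1}(B\setminus D)$ and $\iota_e(B\setminus D')$ are complementary in $Z$. So, by (2), every merged member of either kind has the form
$$S=(T\times\{0\})\cup\big(g(Z\setminus T)\times\{1\}\big),\qquad T\subseteq Z,\quad g\in G.$$
The involution $\phi_S$ that exchanges $(x,0)$ and $(gx,1)$ maps $S$ onto its complement. It belongs to the wreath product $\widetilde G=G\wr C_2$, a 2-group of order at most $2^{13}$.

*Filling the zeros.* Concatenate the images of the merged system under all $w\in\widetilde G$. Merge the member indexed by $(w,S)$ with the member indexed by $(w\phi_S,S)$. Every resulting member is the whole of $Z\times\mathbb F_2$. The associated weighing matrix therefore has no zero entry. Since $|Z|=|A|+|B|$, the lemma follows. ∎

## 4. The basic marked systems

For $T\subseteq\mathbb Z_d$, let $[T]$ denote the $0/1$ circulant whose $(x,y)$ entry is 1 exactly when $x-y\in T$.

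**Lemma 7.** *Let $\nu>1$ be an $a$-th power, and let $d\le\nu^\theta$. Let $G_0,\dots,G_4$ be weighing matrices, possibly zero, that have symmetric supports and lie in a commutative $*$-algebra of matrices. Let $T_1,\dots,T_4\subseteq\mathbb Z_d$ be arithmetic progressions with $T_j=-T_j$. Suppose that*
$$P=|G_0|\otimes I_{\nu^4}\otimes I_d+\sum_{j=1}^4|G_j|\otimes J_{\nu^4}\otimes[T_j]$$
*is a $0/1$ matrix. Then the column supports of $P$ form a cheap system.*

*Proof.* Let $\Sigma$ be the cyclic shift of order $d$. For $1\le j\le4$, write $T_j=\{u+lv:0\le l<|T_j|\}$ and take a $(c\nu,|T_j|)$-array. Replace each of its entries $p(z)$ by $G_j\otimes\Sigma^up(\Sigma^v)$. This gives a scalar multiple of a unitary matrix, made of $c\nu\times c\nu$ blocks. Each block has support $|G_j|\otimes[T_j]$ and nonzero entries in $\mathbb U$.

All these blocks lie in one commutative $*$-algebra, and the four supports are symmetric and disjoint. Two rounds of Lemma 3 therefore give a weighing matrix with $8c^4\nu^4$ block rows, in which every block has support $\sum_{j\ge1}|G_j|\otimes[T_j]$.

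Put $k=8c^4$, and regard this matrix as a $k\times k$ block matrix $U$. Its blocks have the symmetric support $\sum_{j\ge1}|G_j|\otimes J_{\nu^4}\otimes[T_j]$, and they commute with $G_0\otimes I\otimes I$. Apply Lemma 3 to $U$ and $V=H\otimes(G_0\otimes I\otimes I)$, where $H$ is a Hadamard matrix of order $k$. The result is a weighing matrix made of $2k^2\times2k^2$ blocks, each with support $P$. ∎

### Parameters

For the rest of this section and the next, let $\nu_0,\nu_1>1$ be $a$-th powers, with $\nu_0$ odd and $\nu_1$ a power of two. Put
$$\mu=\nu_0^4,\qquad\kappa=\nu_1^4,\qquad\lambda=\kappa^2,\qquad M=\mu\lambda.$$
Let $\rho$ be a positive multiple of $2M$. Call an integer $L$ *admissible* if
$$\mu\mid L,\qquad\lambda\mid L+1,\qquad100\rho\le L<\min(\nu_0,\nu_1)^\theta .$$
The two divisibility conditions say that $L\equiv L_*\pmod M$, for a fixed $L_*$ with $0\le L_*<M$.

Let $(L',\beta)$ be either $(L,\mu)$ or $(L+1,\lambda)$. For $y\in\mathbb Z_{L'}$, define the interval
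$$\langle y\rangle_\beta=\{\beta\lfloor y/\beta\rfloor+j:0\le j<\rho\}\subseteq\mathbb Z_{L'} .$$

### The list $\mathcal D(L)$

A *ring* of length $L$ is the set $(\{0,\dots,L-1\}\times\mathbb F_2)\cup\{\infty\}$. The points with second coordinate $e$ form its *layer* $e$. For $e\in\mathbb F_2$, define maps $\alpha_e$ from $\mathbb Z_L$ and $\alpha'_e$ from $\mathbb Z_{L+1}$ into the ring by
$$\alpha_e(y)=(y,e),\qquad\alpha'_e(y)=(y,e+1)\quad(0\le y<L),\qquad\alpha'_e(L)=\infty .$$

Let $Y(L)$ be the disjoint union of two rings of length $L$, numbered 0 and 1. The list $\mathcal D(L)$ consists of the following subsets of $Y(L)$.

- In each ring, it contains the sets
$$\alpha_e\langle y\rangle_\mu\ \cup\ \alpha'_e\langle y+1\rangle_\lambda\qquad(0\le y<L,\ e\in\mathbb F_2).\tag{3}$$
- For each $e\in\mathbb F_2$, it contains one *exceptional* set. This is the union of $\alpha'_e\langle0\rangle_\lambda$ in ring 0 and $\alpha'_{e+1}\langle0\rangle_\lambda$ in ring 1.

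Thus $|\mathcal D(L)|=|Y(L)|=2(2L+1)$, and each member has size $2\rho$. We write $fY(L)$ and $f\mathcal D(L)$ for $f$ disjoint copies.

**Proposition 8.** *Let $L$ be admissible, and consider the marked system $(fY(L),D)_{D\in f\mathcal D(L)}$ on $fY(L)$.*

- *It is plus-cheap if a complex Hadamard matrix of order $f$ exists.*
- *It is minus-cheap if a skew Hadamard matrix of order $f$ exists.*

*Proof.* We treat both cases together. "Cheap" refers to the sign under consideration, and $H_f$ is the given matrix of order $f$.

**Step 1: coordinates.** For either choice of $(L',\beta)$, put $X_{L'}=[f]\times\mathbb F_2\times\mathbb Z_{L'}$. For $x=(p,\tau,y)\in X_{L'}$, define
$$F_x=[f]\times\{(\tau,y)\},\qquad D_x=\{(p,\tau+1)\}\times\langle-1-y\rangle_\beta .$$
Put $m=L'/\beta$ and $r=\rho/\beta$. Note that $r$ is even.

Divide $\mathbb F_2\times\mathbb Z_{L'}$ into blocks $(\tau,b)$ of size $\beta$, where $b=\lfloor y/\beta\rfloor\in\mathbb Z_m$. Label the blocks bijectively by $\mathbb Z_{2m}$:
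$$(0,b)\mapsto2b,\qquad(1,b)\mapsto r-3-2b .$$
If $x$ lies over the block $(\tau,b)$, then $D_x$ consists of the blocks $(\tau+1,-1-b+j)$ for $0\le j<r$, with the same first coordinate $p$ as $x$. For either value of $\tau$, their labels differ from the label of $(\tau,b)$ by exactly the elements of
$$T=\{\pm1,\pm3,\dots,\pm(r-1)\}.$$
So the lists $(F_x)$ and $(D_x)$ have incidence matrices $J_f\otimes I_\beta\otimes I_{2m}$ and $I_f\otimes J_\beta\otimes[T]$.

When $\beta=\lambda=\kappa^2$, regard each block as a $\kappa\times\kappa$ grid. Let $(R_x)$ and $(C_x)$ be the lists with incidence matrices
$$J_f\otimes I_\kappa\otimes J_\kappa\otimes I_{2m}\qquad\text{and}\qquad J_f\otimes J_\kappa\otimes I_\kappa\otimes I_{2m}.$$
Thus $R_x$ and $C_x$ are the products of $[f]$ with the grid row and the grid column through $x$.

**Step 2: two cheap marked systems.** Consider the following marked systems, indexed by $(x,e)$. The first is on $X_L\times\mathbb F_2$ and the second is on $X_{L+1}\times\mathbb F_2$:
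$$\Big((X_L\times\{e\})\cup(F_x\times\{e+1\}),\ \ D_x\times\{e\}\Big),\tag{4}$$
$$\Big(\big((X_{L+1}\setminus R_x)\times\{e\}\big)\cup\big((C_x\setminus F_x)\times\{e+1\}\big),\ \ D_x\times\{e\}\Big).\tag{5}$$

For (4), put $\omega=\mu$ and let $Q_0=Q_1$ be the $1\times1$ matrix $(1)$. For (5), put $\omega=\kappa$, $Q_0=J_\kappa-I_\kappa$ and $Q_1=J_\kappa$. In both cases the sets and the marks have incidence matrices
$$\begin{aligned}
P={}&E\otimes J_f\otimes Q_0\otimes I_\omega\otimes I_{2m}\\
&+I_2\otimes J_f\otimes Q_0\otimes J_\omega\otimes[\{0\}]\\
&+I_2\otimes J_f\otimes Q_1\otimes J_\omega\otimes[\mathbb Z_{2m}\setminus\{0\}],\\[2pt]
\Delta={}&I_2\otimes I_f\otimes Q_1\otimes J_\omega\otimes[T].
\end{aligned}$$

The plus system has incidence matrix $I_2\otimes P+E\otimes\Delta$. This has the form in Lemma 7, with $\nu^4=\omega$ and $d=2m$.

The minus system has incidence matrix $P-\Delta$. Let $T'$ be the set of odd residues outside $T$, and $T''$ the set of nonzero even residues. Both are symmetric arithmetic progressions. We obtain $P-\Delta$ by replacing the last term of $P$ with
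$$I_2\otimes J_f\otimes Q_1\otimes J_\omega\otimes([T']+[T''])\ +\ I_2\otimes(J_f-I_f)\otimes Q_1\otimes J_\omega\otimes[T].$$
This again has the form in Lemma 7.

It remains to supply the matrices $G_j$. Let $H_\kappa$ be a skew Hadamard matrix of order $\kappa$. In the tensor factors preceding $I_\omega$ or $J_\omega$, make the replacements
$$J_f\mapsto H_f,\qquad J_f-I_f\mapsto H_f-I_f,\qquad J_\kappa\mapsto H_\kappa,\qquad J_\kappa-I_\kappa\mapsto H_\kappa-I_\kappa.$$
The second replacement is needed only in the minus case, where $H_f$ is skew. The resulting tensor products are weighing matrices with the required supports. They lie in a commutative $*$-algebra, because $E$, $H_f$ and $H_\kappa$ are normal. By Lemma 7, both (4) and (5) are cheap.

**Step 3: cancelling grid rows against grid columns.** Transposing every grid preserves the marks. So the system obtained from (5) by interchanging $R_x$ and $C_x$ is also cheap. Concatenate it with (5), and merge member $(x,e)$ of (5) with member $(x,e+1)$ of the transposed system. The two sets are disjoint, and the result is
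$$\big((X_{L+1}\setminus F_x)\times\mathbb F_2,\ D_x\times\mathbb F_2\big).$$
After removing duplication, we obtain the cheap marked system
$$(X_{L+1}\setminus F_x,\ D_x)_{x\in X_{L+1}}\quad\text{on }X_{L+1}.\tag{6}$$

**Step 4: gluing the lengths $L$ and $L+1$.** This step is in the spirit of Miyamoto's construction [11], which also combines matrices of neighbouring orders.

Juxtapose (4) with two copies of (6), indexed by $e\in\mathbb F_2$. All the sets have size $f(2L+1)$, all the marks have size $\rho$, and each system has as many members as points. Map the ground set onto $fY(L)$ as follows.

- The point $((p,\tau,y),e)$ of (4) goes to $\alpha_e(y)$ in ring $\tau$ of the $p$-th copy of $Y(L)$.
- The point $(p,\tau,y)$ of copy $e$ of (6) goes to $\alpha'_e(y)$ in that same ring.

This map is two-to-one.

For $x=(p,\tau,y)$ with $0\le y<L$, merge member $(x,e)$ of (4) with member $x$ of copy $e$ of (6). The image of the first set consists of layer $e$ of every ring, together with the copy of $F_x$ in layer $e+1$. The image of the second consists of the rest of layer $e+1$ and all the points $\infty$. So the merged set maps bijectively onto $fY(L)$. Its mark maps to the set (3) with parameter $L-1-y$, in ring $\tau+1$ of copy $p$.

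The unused members are those of (6) with $y=L$. Merge member $(p,1,L)$ of copy $e$ with member $(p,0,L)$ of copy $e+1$. The image of the first consists of layer $e+1$ and the points $\infty$ of the rings numbered 0. The image of the second consists of layer $e$ and the points $\infty$ of the rings numbered 1. Again the merged set maps bijectively onto $fY(L)$. Its mark maps to the exceptional set indexed by $e$ in copy $p$.

Folding now gives exactly the marked system in the proposition. ∎

## 5. Changing the lengths of the rings

The members of $\mathcal D(L)$ are short compared with the rings. We show that cutting and rejoining rings changes them only by a single involution.

**Lemma 9.** *Let $L,L^{(1)},\dots,L^{(f)}$ be admissible, with*
$$|L^{(p)}-L|\le L/4\qquad\text{and}\qquad\sum_pL^{(p)}=fL-\rho .$$
*Then there are:*

- *an identification $fY(L)=Y(L^{(1)})\sqcup\dots\sqcup Y(L^{(f)})\sqcup K$, where $|K|=4\rho$;*
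- *a list $\mathcal K$ of $4\rho$ subsets of $K$, each of size $2\rho$, that splits into complementary pairs;*
- *an involution $\pi$ of $fY(L)$ that fixes at least $4\rho$ points outside $K$;*
- *a bijection from the combined list $\mathcal D(L^{(1)}),\dots,\mathcal D(L^{(f)}),\mathcal K$ to $f\mathcal D(L)$ that sends each $D$ to $D$ or to $\pi D$.*

*Proof.* Put $h=\rho/M$.

**Cells.** Divide each ring into the *ordinary cells* $[jM,(j+1)M)\times\mathbb F_2$, for $0\le j<\lfloor L/M\rfloor$, and one *special cell*. The special cell consists of the remaining $2L_*$ points and $\infty$. The cells are cyclically ordered. We identify ordinary cells with one another by translation. A set (3) is *based* at the cell containing $(y,0)$.

The list $\mathcal D(L)$ is described by two local rules, neither of which depends on the admissible length $L$.

(i) Suppose that the base cell and the next $h$ cells are ordinary. Then the member lies in these $h+1$ cells, which we call its *window*. Its position in the window depends only on $e$ and $y\bmod M$. Indeed, if $jM\le y<(j+1)M$, then both intervals in (3) start in $[jM,(j+1)M]$ and have length $hM$.

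(ii) All other members, including the exceptional ones, lie in the two special cells and the $h$ cells on either side of them. Their positions relative to the special cells depend on $L$ only through $L_*$.

Rule (i) also defines a list on a cycle of $2h$ ordinary cells with no special cell. This cycle is $\mathbb Z_{2\rho}\times\mathbb F_2$, and the list has $4\rho$ members. Each member consists of an interval of length $\rho$ in each layer. The members with parameters $(y,e)$ and $(y+\rho,e)$ are complementary. This cycle and list will be $K$ and $\mathcal K$.

**Switches.** A *cut* is a boundary between consecutive ordinary cells. To *switch* two cuts is to exchange the successors of the two cells that precede them. Switching the two ends of an arc detaches it as a separate cycle. Given arcs in two different rings, switching their initial cuts and also their final cuts exchanges the arcs.

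In one ring, detach an arc of $2h$ cells to form $K$. We then use exchanges to give both rings of copy $p$ the length $L^{(p)}$. The numbers of cells that the $2f$ rings must gain through exchanges have sum
$$2\sum_p\frac{L^{(p)}-L}{M}+2h=0 .$$
Each has absolute value at most $\Lambda=L/(4M)+2h$. Order the rings so that all partial sums $s_j$ of these gains satisfy $|s_j|\le\Lambda$. To do so, whenever the current sum is nonzero, choose a next term of the opposite sign.

For $1\le j<2f$, exchange an arc of $u_j$ cells in ring $j$ with an arc of $v_j$ cells in ring $j+1$, where
$$v_j-u_j=s_j,\qquad\min(u_j,v_j)=2h .$$
Ring $j$ then gains $s_j-s_{j-1}$ cells, as required. Here $s_0=s_{2f}=0$.

Each original ring must contain at most three arcs. Choose them disjoint, and separated from one another and from the special cell by at least $3h$ ordinary cells. There is room, since $L\ge100\rho$ gives
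$$2(2h+\Lambda)+2h+12h=22h+\frac L{2M}\le0.72\,\frac LM\le\Big\lfloor\frac LM\Big\rfloor .$$

Perform all the switches. Each ring keeps its special cell and acquires the required length. This gives the stated identification. Rules (i) and (ii), applied to the new cyclic orders, give exactly the lists $\mathcal D(L^{(p)})$ and $\mathcal K$.

**The involution.** The *zone* of a chosen cut consists of the $h$ cells before it and the $h$ cells after it, in the original order. The zones are pairwise disjoint, and they avoid the cells involved in rule (ii). Each chosen cut is switched with exactly one other.

For each switched pair, let $\pi$ exchange, in order, the $h$ cells after one cut with the $h$ cells after the other. Let $\pi$ fix all other cells. In particular it fixes the $3h$ cells following a special cell. These contain $6\rho$ points and lie outside $K$.

Match each old member of type (i) with the new member having the same base cell, the same $e$ and the same $y\bmod M$. Suppose that its base is one of the $h$ cells before a chosen cut. Then its old window lies in the zone of that cut. Its new window is the image of the old one under $\pi$, cell by cell and in order. So the old and new members are exchanged by $\pi$.

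Every other window crosses no chosen cut and is unchanged. The members of type (ii) are also unchanged. ∎

## 6. Proof of Theorem 1

Hadamard orders can be doubled, and $t(n)$ is finite for each odd $n$. It therefore suffices to bound $t(n)$ for all sufficiently large odd $n$. All asymptotic notation below refers to $n\to\infty$.

### Choice of parameters

A positive integer of size $n^{O(1)}$ has $O(\log n)$ prime factors. So there are primes of size $n^{o(1)}$ that do not divide it.

Choose a prime $p_0=n^{o(1)}$ that does not divide $2n(cn-1)$. Let $\nu_0$ and $\nu_1$ be the least powers of $p_0^a$ and $2^a$, respectively, that are at least $n^{1/\theta}$. Define $\mu,\kappa,\lambda,M,L_*$ as in Section 4. Then
$$M=\nu_0^4\nu_1^8=n^{12/\theta+o(1)}.$$
The number $m_*=2L_*+1$ is odd and congruent to 1 modulo $\mu$. Both $m_*$ and $n$ are therefore coprime to $2M$.

Choose distinct primes $p_1,p_3=n^{o(1)}$ that do not divide $M(4c^2M^2-1)$. Let $\eta_1$ and $\eta_3$ be the least powers of $p_1^a$ and $p_3^a$, respectively, that are at least $M^2$.

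We seek a positive integer $g_2$ such that $cg_2-1$ is prime and
$$g_2m_*\equiv n\pmod{2M},\qquad g_2\equiv2M\pmod{\eta_1},\qquad g_2\equiv-2M\pmod{\eta_3}.$$
These congruences prescribe one residue class for $cg_2-1$ modulo $2cM\eta_1\eta_3=n^{60/\theta+o(1)}$. Modulo $2,p_0,p_1,p_3$, this class is respectively
$$-1,\qquad cn-1,\qquad2cM-1,\qquad-2cM-1 .$$
It is therefore a reduced class. By Linnik's theorem there is a solution with $g_2\le n^{330/\theta+o(1)}$.

Put
$$g_1=g_2-2M,\qquad g_3=g_2+2M .$$
Since $\eta_3\mid g_3$, we have $g_3\ge M^2$. Hence $g_1>0$, and both $g_1/g_2$ and $g_3/g_2$ tend to 1. Each $g_j$ is coprime to $2M$, and their differences are $2M$ or $4M$. So $2M,g_1,g_2,g_3$ are pairwise coprime.

By the Chinese remainder theorem there is a positive integer $\rho'\le2Mg_1g_2g_3\le n^{1002/\theta+o(1)}$ with
$$\rho'\equiv0\pmod{2M},\qquad\rho'\equiv n\pmod{g_1g_3},\qquad\rho'\equiv-n\pmod{g_2}.$$
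The three integers
$$\frac{n-\rho'}{g_1},\qquad\frac{n+\rho'}{g_2},\qquad\frac{n-\rho'}{g_3}$$
are congruent to $m_*$ modulo $2M$. Write them as $2L_1+1$, $2L_2+1$ and $2L_3+1$. Then each $L_j\equiv L_*\pmod M$.

Finally put $N=cn$, $\rho=c\rho'$ and $f_j=cg_j$. We have
$$f_1(2L_1+1)=f_3(2L_3+1)=N-\rho,\qquad f_2(2L_2+1)=N+\rho,\qquad f_1+f_3=2f_2.\tag{7}$$
Since $\theta=2000$, we have $\rho\le n^{0.501+o(1)}$ and $n^{0.835-o(1)}\le L_j<n$. Thus all three $L_j$ are admissible for large $n$. Also $L_1/L_2$ and $L_3/L_2$ tend to 1.

### The three marked systems

For $j=1,3$ we have $f_j=c\eta_j\ell$ for an integer $\ell$ with $1\le\ell\le n\le\eta_j^\theta$. By (1), there are complex Hadamard matrices of orders $f_1$ and $f_3$. The prime $f_2-1$ is congruent to 3 modulo 4, so there is a skew Hadamard matrix of order $f_2$.

Put $Y_j=f_jY(L_j)$ and $\mathcal D_j=f_j\mathcal D(L_j)$. By Proposition 8, the marked system $(Y_j,D)_{D\in\mathcal D_j}$ is plus-cheap for $j=1,3$ and minus-cheap for $j=2$. By (7),
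$$|Y_1|=|Y_3|=2(N-\rho),\qquad|Y_2|=2(N+\rho).$$

### Matching the marks

The integers $f_1$ and $f_3$ are even, and (7) gives
$$\frac{f_1}2+\frac{f_3}2=f_2,\qquad\frac{f_1}2L_1+\frac{f_3}2L_3=\frac{N-\rho-f_2}2=f_2L_2-\rho .$$
So Lemma 9 applies to $Y_2$, with $f_1/2$ target lengths equal to $L_1$ and $f_3/2$ equal to $L_3$.

Apply it to two copies $B^1,B^2$ of $Y_2$. We obtain involutions $\pi^1,\pi^2$, lists $\mathcal K^1,\mathcal K^2$, and decompositions
$$B^j=Y_1^j\sqcup Y_3^j\sqcup K^j\qquad(j=1,2).$$
Here $Y_1^j$ consists of $f_1/2$ copies of $Y(L_1)$, and $Y_3^j$ consists of $f_3/2$ copies of $Y(L_3)$. Identify $Y_1$ with $Y_1^1\sqcup Y_1^2$ and $Y_3$ with $Y_3^1\sqcup Y_3^2$. Each of these four halves carries exactly $N-\rho$ members of $\mathcal D_1$ or $\mathcal D_3$.

Put
$$A=Y_1\sqcup Y_3,\qquad K=K^1\sqcup K^2,\qquad B=B^1\sqcup B^2=A\sqcup K .$$

Pair the members in $Y_1^1$ arbitrarily with those in $Y_3^2$, and the members in $Y_3^1$ with those in $Y_1^2$. Let $\mathcal A$ be the list of unions of these pairs. Each pair has one member of $\mathcal D_1$ and one of $\mathcal D_3$. By juxtaposition and merging, $(A,D)_{D\in\mathcal A}$ is plus-cheap.

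Pair each member of $\mathcal K^1$ with its copy in $\mathcal K^2$, and let $\mathcal K$ be the list of unions. This list splits into pairs that are complementary in $K$.

Every pair used to form $\mathcal A$ or $\mathcal K$ has one member in $B^1$ and one in $B^2$. The bijections of Lemma 9 therefore turn these pairs into a pairing between the two copies of $\mathcal D_2$. Let $\mathcal B$ be the list of unions of the resulting pairs. By juxtaposition and merging, $(B,D)_{D\in\mathcal B}$ is minus-cheap. Each member of $\mathcal B$ is the image of the corresponding member of $\mathcal A$ or $\mathcal K$ under an element of $\langle\pi^1,\pi^2\rangle$.

All members of the three lists have size $s=4\rho$, and $|K|=8\rho=2s$. The lists have $|A|$, $|K|$ and $|B|$ members respectively. Each $\pi^j$ fixes at least $4\rho=|K^j|$ points of $A\cap B^j$. All the hypotheses of Lemma 6 hold, and
$$|A|+|B|=4(N-\rho)+4(N+\rho)=8cn .$$

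We obtain a complex Hadamard matrix of order $8kcn$, where $k$ is a bounded power of two. This gives a real Hadamard matrix of order $16kcn$. Since $c$ is a fixed power of two, $t(n)$ is bounded. ∎
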